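\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\back}{\backslash}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title[Bent Special Cycles in Hyperbolic Manifolds]
{Bent Special Cycles and the Homology of Arithmetic Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
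\maketitle

\section{Introduction}

Since the work of Millson \cite{M}, the totally geodesic `special' cycles
defined by rational subspaces have been the main geometric source of homology
in arithmetic hyperbolic manifolds. Kudla and Millson \cite{KM} proved that
their classes are the Fourier coefficients of a Siegel modular form, and Funke
and Millson \cite{FM} extended the resulting theta lift to closed forms which
do not decay at the cusps.

It is natural to ask how much of the homology such cycles account for.
Bergeron, Millson and Moeglin \cite{BMM} showed that in a compact congruence
manifold of dimension $p$ they span the rational homology in codimension
$n<p/3$, and that this can fail for $p=3$, $n=1$. For closed hyperbolic
$3$-manifolds Liu and Markovic \cite{LM}, building on \cite{KaM}, found a
substitute: every second homology class has a multiple represented by a
connected quasi-Fuchsian surface, assembled from nearly geodesic pairs of pants.
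That method is limited to surfaces. Nearly geodesic hypersurfaces of higher
dimension were constructed by Han and Jiang \cite{HJ}, but we know of no result
which produces nearly geodesic submanifolds of dimension at least three in an
arbitrary homology class.

In this paper we show that in the compact case special cycles account for
\emph{all} of the rational homology, in every degree, provided that one may cut
them up and reassemble the pieces with arbitrarily small bending.

\vspace{.5cm}

To state the results, let $M=\G\back B$ be a standard arithmetic hyperbolic
manifold of dimension $p$, that is, one defined by a quadratic form (see
Section~2). The group $\G$ need not be a congruence subgroup. We call an
immersion \emph{$\varepsilon$-geodesic} if its second fundamental form has norm
less than $\varepsilon$ everywhere.

\begin{theorem}\label{THA}
Let $2\le k\le p-1$, and assume that $M$ is compact or that $k\le 3$. For every
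$z\in H_k(M,\Q)$ and every $\varepsilon>0$ there are a closed connected oriented
$k$-manifold $\Sigma$ and a minimal $\varepsilon$-geodesic immersion
$\Sigma\to M$, with trivial normal bundle, which represents a positive multiple
of $z$. The group $\pi_1\Sigma$ injects into $\G$, and its image is convex
cocompact.
\end{theorem}

For $k=1$ the role of $\Sigma$ is played by closed geodesics. By the Gauss
equation we obtain

\begin{corollary}
Let $M$ be compact and $2\le k\le p-1$. Every class in $H_k(\G,\Q)$ has a
positive multiple which is the fundamental class of a quasiconvex subgroup
$\pi_1\Sigma\subset\G$, where $\Sigma$ is a closed $k$-manifold with sectional
curvatures arbitrarily close to $-1$.
\end{corollary}

The manifold $\Sigma$ is obtained by smoothing a polyhedral manifold which we
call a \emph{bent special cycle}. Each of its faces is a large compact hyperbolic
manifold with corners, immersed in a special cycle of the same dimension, and
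adjacent top dimensional faces are almost tangent to one another.

Small angles alone are easy to achieve, since any smooth cycle has a fine
polyhedral approximation. The difficulty is to make the faces large while
keeping the angles and, up to a multiple, the homology class. We do this one
skeleton at a time. At each stage the skeleton already built determines a
null-homologous hypersurface in a special cycle. This hypersurface intersects
itself in an uncontrolled way, and we have to fill it by an immersed manifold
\emph{without branching}. This is made possible by our second main result.

\begin{theorem}\label{THB}
Let $N$ be a closed oriented hyperbolic manifold of dimension $d\ge2$ whose
fundamental group acts properly and cocompactly on a CAT(0) cube complex. Let
$S\to N$ be a closed cooriented quasiconvex hypersurface, not necessarily
connected or embedded. Then $[S]=0$ in $H_{d-1}(N,\Q)$ if and only if some finite
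cover of $S$ of constant degree is the cooriented boundary of a compact
hyperbolic manifold which immerses isometrically in $N$.
\end{theorem}

Quasiconvex hypersurfaces are defined in Section~5; totally geodesic ones are
examples. The hypothesis on $N$ holds for compact standard arithmetic manifolds
and for all closed hyperbolic $3$-manifolds (\cite{KaM,BW}). For geodesics on a
surface the theorem is due to Calegari \cite{C}.

Theorem~\ref{THB} also gives a geometric meaning to the relations which come
from modularity. Let $M$ be compact and of congruence type, and let $C_\beta$ be
the composite special cycles of codimension one. By \cite{KM} their generating
series lies in $H^1(M,\Q)\otimes\mathcal M$ for a finite dimensional space
$\mathcal M$ of modular forms of weight $\frac{p+1}2$. Hence we have

\begin{corollary}
Let $a_\beta$ $(\beta\gg0)$ be integers, almost all zero, such that
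$\sum a_\beta c_f(\beta)=0$ for the Fourier coefficients $c_f$ of every
$f\in\mathcal M$. Then a positive multiple of the cycle $\sum a_\beta C_\beta$ is
the boundary of an isometrically immersed compact hyperbolic manifold with
totally geodesic boundary.
\end{corollary}

\vspace{.5cm}

Several ideas are borrowed. Replacing cells by hyperbolic manifolds with corners
is the strict hyperbolization of Charney and Davis \cite{CD}. The use of large
pieces to pinch curvature goes back to Gromov and Thurston \cite{GT} and to
Ontaneda \cite{O}, and bending along special cycles was studied by Johnson and
Millson \cite{JM}. The proof of Theorem~\ref{THB} is an induction along a
hierarchy in the manner of Wise \cite{W} and Agol \cite{A}, and it depends on
their theorems.

We do not settle the non-compact case in degrees $k\ge4$. There every special
cycle of dimension $k$ has cusps, whereas our proof of Theorem~\ref{THB} needs a
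word-hyperbolic fundamental group.

\section{Preliminaries}

Let $F\subset\R$ be a totally real number field. Let $V$ be an $F$-vector space
of dimension $p+1$ with a symmetric bilinear form $(\;,\;)$ which has signature
$(p,1)$ on $V_\R=V\otimes_F\R$ and is definite at the other real places.
Hyperbolic space $B$ is a component of $\{Z\in V_\R:(Z,Z)=-1\}$. We call
$M=\G\back B$ \emph{standard arithmetic} if $\G$ is a torsion-free group of
isometries commensurable with the unit group of a lattice $L\subset V$. The
manifold $M$ is compact exactly when $V$ is anisotropic, so it can be
non-compact only for $F=\Q$.

A finite covering is surjective on rational homology. In proving
Theorem~\ref{THA} we may therefore pass to subgroups of finite index. We assume
that $\G$ is a neat subgroup of $SO(L)$ and fix an orientation of $M$.

For a positive definite subspace $U\subset V$ with pointwise stabilizer $\G_U$,
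put
\begin{equation}
B_U=\{Z\in B:Z\perp U\},\qquad C_U=\G_U\back B_U.
\end{equation}
The \emph{special cycle} $C_U$ is orientable. It is compact if $U^\perp$ is
anisotropic, and it is standard arithmetic if its dimension is at least two. We
write $\pr_U:V_\R\to U_\R$ for the orthogonal projection.

\begin{lemma}\label{cone}
Let $Q\subset U_\R$ be a closed convex cone and $P=\{Z\in B:\pr_UZ\in Q\}$. Then
$P$ is convex, and $\sinh d(Z,P)=\dist(\pr_UZ,Q)$ for all $Z\in B$.
\end{lemma}

\begin{proof}
Convexity is clear. Suppose $u=\pr_UZ\notin Q$. Let $u_0$ be the nearest point of
$Q$ and let $a$ be the unit vector along $u-u_0$. Then $(a,u_0)=0$, and $P$ lies
in the half-space $(a,\cdot)\le0$. The hyperbolic sine of the distance from $Z$
to this half-space is $(a,Z)=|u-u_0|$. The nearest point of the half-space is a
positive multiple of $Z-(a,Z)a$, and so belongs to $P$.
\end{proof}

We shall use the following known results.

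\medskip
\noindent\textbf{(A)} (\cite{BHW,HW2}) Geometrically finite subgroups of a
standard arithmetic group $\G$ are separable. If $M$ is compact, $\G$ acts
properly and cocompactly on a CAT(0) cube complex.

\medskip
\noindent\textbf{(B)} (\cite{A,HW1}) Let $G$ be a word-hyperbolic group which is
the fundamental group of a finite non-positively curved cube complex. Then $G$ is
virtually special, and its quasiconvex subgroups are separable.

\medskip
Separability is used in two ways. A compact subset of the covering space of a
separable subgroup embeds in an intermediate finite cover \cite{Sc}. Also, if
$H'\subset H$ has finite index and $H'$ is separable in $G$, then
$G'\cap H\subset H'$ for some normal subgroup $G'$ of finite index in $G$.

\medskip
\noindent\textbf{(C)} (\cite{W,AGM}, together with \cite{Os}) Let $G$ be as in
(B), and let $H_1,\dots,H_s$ be a malnormal family of quasiconvex subgroups.
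There are subgroups $\dot H_i\subset H_i$ of finite index with the following
property. If $H_i'\subset\dot H_i$ is normal and of finite index in $H_i$ for each
$i$, then $G$ has a normal subgroup $G'$ of finite index with $G'\cap H_i=H_i'$
for all $i$. This is the usual consequence of the malnormal special quotient
theorem.

\medskip
\noindent\textbf{(D)} (\cite[Ch.~3]{CDP}) Given $\delta$ and $\lambda_0$, there
are $R_0$ and $\lambda$ with the following property. A unit speed path in a
$\delta$-hyperbolic geodesic space is a $\lambda$-bi-Lipschitz embedding if all its
subpaths of length at most $R_0$ are $\lambda_0$-bi-Lipschitz embeddings. (The
additive constant in the usual statement is absorbed by enlarging $R_0$.)

\medskip
\noindent\textbf{(E)} (\cite{Sa,HrW}) Let $G$ be word-hyperbolic. Take finitely
many partitions of $G$ into two sets, each preserved by a quasiconvex subgroup
which acts cocompactly on the frontier of the partition in a Cayley graph. Then
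$G$ acts cocompactly on the CAT(0) cube complex dual to the translates of these
partitions.

\section{Bent Special Cycles}

Fix $k$ as in Theorem~\ref{THA}, put $n=p-k$, and let $\eta>0$ be small. Constants
implied in $O(\eta)$ depend only on $p$.

\begin{definition}
A \emph{datum} $\tau$ consists, for each $1\le i\le n$, of disjoint nonempty finite
sets $A_i^+,A_i^-\subset V$, given up to a common translation, and of integers
$1\le r_i^\pm\le|A_i^\pm|$. The vectors $x-x'$ with $x\in A_i^+$, $x'\in A_i^-$ are
the \emph{normals of color $i$}. We require:
\begin{itemize}
\item[(D1)] The span $U(\tau)$ of all normals is positive definite and has
dimension $\sum_i(|A_i^+|+|A_i^-|-1)$.
\item[(D2)] $|(y,y')-\delta_{ii'}|<\eta^2$ for normals $y,y'$ of colors $i,i'$.
\end{itemize}
\end{definition}

We write $B_\tau,\G_\tau,C_\tau$ for the objects attached to $U(\tau)$, and we put
$\dim\tau=\dim B_\tau\le k$. An element of $\G$ fixing $\tau$ permutes the normals.
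Since $\G$ is neat, the stabilizer of $\tau$ is therefore $\G_\tau$. A datum of
dimension $k$ is just a nearly orthonormal $n$-frame in $V$.

Let $f_i^\pm(Z)$ be the $r_i^\pm$-th smallest of the numbers $(x,Z)$,
$x\in A_i^\pm$, counted with multiplicity. We define
\begin{equation}
g_\tau=(f_i^+-f_i^-)_{1\le i\le n}:B\to\R^n,\qquad K_\tau=g_\tau^{-1}(0).
\end{equation}
A point $Z\in K_\tau$ has a \emph{label} $\tau|Z$. It is the datum obtained by
keeping only those $x\in A_i^\pm$ with $(x,Z)=f_i^\pm(Z)$, and by lowering
$r_i^\pm$ by the number of $x$ with $(x,Z)<f_i^\pm(Z)$. Near $Z$ the functions
$g_\tau$ and $g_{\tau|Z}$ agree, and so do the labelled sets $K_\tau$ and
$K_{\tau|Z}$.

The points of $K_\tau$ at which all the numbers $(x,Z)-f_i^\pm(Z)$ have prescribed
signs $-,0,+$ form a \emph{cell}. A cell has a constant label $\tau'$ and is an
open convex subset of $B_{\tau'}$. Its closure is a union of cells and is the
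preimage of a polyhedral cone in $U(\tau)_\R$. The smallest cell is $B_\tau$.

\begin{lemma}\label{flat}
For $Z\in K_\tau$ choose a normal $y_i$ of $\tau|Z$ of each color, and put
$\ell_Z=((y_i,\cdot))_i$. On the ball of radius $10$ about $Z$, the function
$g_\tau-\ell_Z$ is $O(\eta)$ and is $O(\eta)$-Lipschitz. If $Z'\in K_\tau$ lies in
this ball, then $\ell_{Z'}-\ell_Z=O(\eta)$ there in the $C^4$ norm.
\end{lemma}

\begin{proof}
Regard the $i$-th component of $g_\tau-\ell_Z$ as a function on $U(\tau)_\R$. It is
continuous and piecewise linear, with pieces $(v,\cdot)$ where $v=y-y_i$ and $y$ is
a normal of color $i$. By (D2) we have $|v|<2\eta$. The function vanishes on the
cone $\R_{\ge0}\pr Z$. By Lemma~\ref{cone}, every point $Z'$ of the ball projects to
within $\sinh10$ of this cone. So the value at $Z'$ is $O(\eta)$.

If $(v,\cdot)$ is a piece which gives the value at $Z'$, it follows that the
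majorant $(v,v)+2(v,Z')^2$ is $O(\eta^2)$. Hence $(v,\cdot)=O(\eta)$ in $C^4$ on the
ball. This proves the remaining assertions.
\end{proof}

The $y_i$ are nearly orthonormal tangent vectors at $Z$. So on the ball of radius
$9$ the set $K_\tau$ is an $O(\eta)$-Lipschitz graph over the totally geodesic
$k$-plane $\ell_Z=0$. In particular $K_\tau$ is a topological $k$-manifold, and
$g_\tau$ orients it.

The next observation is the reason for allowing arbitrary $r_i^\pm$.

\begin{lemma}\label{balance}
Let $\sigma$ be a datum of dimension $d-1$. Each $d$-dimensional cell of $K_\sigma$,
with label $\tau$ say, is one of the two half-spaces of $B_\tau$ bounded by
$B_\sigma$. There is exactly one datum $\sigma'$ with the same vectors as $\sigma$
for which the other half-space is a cell of $K_{\sigma'}$ with label $\tau$.
\end{lemma}

\begin{proof}
By (D1), $\tau$ arises by deleting a single vector $x$ from one set $A_i^\pm$. Let
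$r$ be the corresponding integer of $\tau$. The two half-spaces are those where
$(x,\cdot)$ is larger, respectively smaller, than the common value of the remaining
members of this set. The first is a cell with label $\tau$ exactly when the
corresponding integer is $r$, and the second exactly when it is $r+1$. In both
cases the other integers have to be those of $\tau$.
\end{proof}

\vspace{.5cm}

Let $\T$ be a $\G$-invariant set of data, finite modulo $\G$, and closed under
deleting vectors and changing the integers $r_i^\pm$. We topologize
$\{(\tau,Z):\tau\in\T,\ Z\in B_\tau\}$ by declaring the maps $Z\mapsto(\tau|Z,Z)$ to
be open embeddings of the $K_\tau$. Let $\E$ be the quotient by $\G$. It is a
non-Hausdorff oriented $k$-manifold mapping to $M$, and as a set
\begin{equation}
\E=\coprod_{\tau\in\G\back\T}C_\tau .
\end{equation}
Let $\E_d$ be the union of the $C_\tau$ of dimension at most $d$.

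\begin{definition}
A \emph{$d$-complex} is a compact Hausdorff space $Y$ with a local homeomorphism
$Y\to\E_d$. We let $\mu_\tau(Y):C_\tau\to\Z$ be the function which counts preimages.
A \emph{bent special cycle} is a $k$-complex.
\end{definition}

Thus a $d$-complex is locally the $d$-skeleton of some $K_\tau$, together with its
labels. A bent special cycle $Y$ is a closed oriented manifold, and its fundamental
cycle in $M$ is
\begin{equation}\label{chain}
\sum_{\tau\in\G\back\T,\ \dim\tau=k}\mu_\tau(Y)\,C_\tau .
\end{equation}
The \emph{reverse} of a datum is obtained by interchanging $(A_1^+,r_1^+)$ and
$(A_1^-,r_1^-)$; this reverses the orientation of $K_\tau$. Two $k$-dimensional
members of $\T$ are \emph{adjacent} if they label the two top cells of $K_\sigma$ for
some $\sigma\in\T$ of dimension $k-1$.

\begin{proposition}\label{start}
Under the hypotheses of Theorem~\ref{THA}, and after passing to a finite cover of
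$M$, there are a nonempty $\T$ and a bent special cycle $Y^0$ representing a positive
multiple of $z$, such that
\begin{itemize}
\item[(i)] all $C_\tau$ are compact;
\item[(ii)] $\T$ is closed under reversal;
\item[(iii)] modulo $\G$, any two $k$-dimensional members of $\T$ are joined by a
chain of adjacent ones.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $M$ is compact, so that (i) is automatic.

Rational stable cohomotopy is rational cohomology \cite{Se}. So a positive multiple
of $z$ is represented by a closed framed submanifold $\Sigma_0\subset M\times\R^s$ for
some $s$. The bundles $T\Sigma_0\oplus\R^n$ and $TM|_{\Sigma_0}$ are stably isomorphic
and have rank $p>k$, so they are isomorphic. By Hirsch's theorem \cite{H},
$\Sigma_0\to M$ is homotopic to an immersion with trivial normal bundle. Give a tubular
neighborhood $\mathcal U$ of $\Sigma_0$ the hyperbolic metric pulled back from $M$. Let
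$g=(g_i):\mathcal U\to\R^n$ be normal coordinates, with orthonormal gradients along
$\Sigma_0$. We work near a compact tube $|g|\le\rho$.

Locally on $\mathcal U$ we have the linear functions $\ell=(x,\cdot)$, $x\in V_\R$. They
satisfy $\operatorname{Hess}\ell=\ell\cdot(\text{metric})$. Put $h_i^+=c+g_i$ and
$h_i^-=c$, where $c$ is a large constant. Let $h$ be one of these functions, and let
$\ell_s$ be the linear function with the same $1$-jet as $h$ at a point $s$. Then
$\ell_s-h$ has positive definite Hessian at $s$. Hence
\[
\ell_s(Z)-h(Z)\asymp d(Z,s)^2\qquad\text{for } d(Z,s)\le\rho_0,
\]
uniformly in $s$, for some $\rho_0>0$.

Let $s$ run through a finite $\delta$-dense set. Perturb each $\ell_s$ by at most
$\delta^2$ so that its vector lies in $V$. Let $\tilde h(Z)$ be the minimum of the
$\ell_s(Z)$ with $d(Z,s)<\rho_0$. The minimum is attained only for $d(Z,s)=O(\delta)$. So
$\tilde h$ is continuous, $\tilde h=h+O(\delta^2)$, and every $\ell_s$ attaining the minimum
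at $Z$ has gradient $\nabla h(Z)+O(\delta)$ there. Put
\[
Y^0=\{Z:|g(Z)|\le\rho,\ \ \tilde h_i^+(Z)=\tilde h_i^-(Z)\text{ for all }i\}.
\]
This is a compact set within $O(\delta^2)$ of $\Sigma_0$.

For $Z\in Y^0$ let $A_i^\pm$ be the set of vectors attaining the minimum $\tilde h_i^\pm(Z)$,
and let $r_i^\pm=1$. A normal of color $i$ is orthogonal to $Z$, so it equals
$\nabla g_i(Z)+O(\delta)$. This gives (D2) for small $\delta$. The vectors occurring at one
point were perturbed independently, and only finitely many collections can occur. For a
generic perturbation, their differences within each color are therefore as independent
as the dimension $p+1$ permits. Since they lie in $Z^\perp$, we obtain (D1).

Near $Z$ the set $Y^0$ coincides with the model $K_\tau$ of this datum. So $Y^0$ is a bent
special cycle for any $\T$ containing these finitely many orbits of data. It is homologous
to $\Sigma_0$, because $g$ and $(\tilde h_i^+-\tilde h_i^-)_i$ are homotopic through maps
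without zeros on the boundary of the tube.

To obtain (ii) and (iii) by enlarging $\T$, it suffices to join any two $k$-dimensional data
by a finite chain: we add such chains, and then the reverses of all the data. The real
$n$-frames satisfying (D2) form a connected open set, since $n<p$. So we need only join two
frames $(y_i)$ and $(y_i')$ in $V$ which are very close to a given real frame $(y_i^0)$.
Choose a unit vector $w$ orthogonal to all $y_i^0$, a small $t>0$, and vectors $y_i''\in V$
very close to $y_i^0+tw$. One color at a time, replace $y_i$ by $y_i''$ and then $y_i''$ by
$y_i'$. Each step is an adjacency, given by a datum with $A_i^-=\{0\}$ and with
$A_i^+=\{y_i,y_i''\}$ or $\{y_i'',y_i'\}$.

Now let $M$ be non-compact, so that $F=\Q$ and $k\in\{2,3\}$. We claim that $V\otimes\Q_v$
contains an anisotropic subspace of dimension $k+1$ for some prime $v$. Take $V'\subset V$ of
signature $(k+1,1)$. If $k=2$, choose $v$ at which the discriminant of $V'$ is not a square.
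If $k=3$, the even Clifford algebra of $V'$ is non-split over $\R$, and we choose a prime
$v$ at which it is non-split. In both cases $V'\otimes\Q_v$ is the sum of a hyperbolic plane
and an anisotropic space of dimension $k$. The latter fails to represent some
$-a\in\Q_v^\times$. Adding a vector of norm $a$ from the hyperbolic plane proves the claim.

Let $e_1,\dots,e_n$ be a basis of the orthogonal complement of this subspace. Let
$L'=v^j(L\otimes\Z_v)$, with $j$ so large that $(y_1,\dots,y_n)^\perp$ is anisotropic whenever
$y_i\in\pm e_i+L'$. Shrink $\G$ so that it preserves each $e_i+L'$. By weak approximation we
can repeat the construction above, using cohomology with compact supports, with the vectors
for $h_i^+$ in $e_i+L'$, those for $h_i^-$ in $L'$, and the frames of the chains in
$\prod_i(\pm e_i+L')$. Then every $U(\tau)^\perp$ is anisotropic, which gives (i).
\end{proof}

\section{Relations among Hyperplanes in Cube Complexes}

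In this section $X$ is a finite non-positively curved cube complex, each component of which
has word-hyperbolic fundamental group. Hyperplanes and their finite covers are again such
complexes. We regard hyperplanes as subcomplexes of the cubical subdivision, and we measure
distances in its $1$-skeleton.

A \emph{wall} is a connected finite cube complex $S$ with a map $S\times[-1,1]\to X$ which, on
universal covers, is an isomorphism onto the carrier of a hyperplane. In other words, it is a
cooriented finite cover of an immersed hyperplane. A \emph{system} is a finite disjoint union
of walls. We write $\bar S$ for $S$ with the opposite coorientation. Counting the signed
crossings of each edge of $X$ with $S$ gives a $1$-cocycle. We call $S$
\emph{null-homologous} if this is a coboundary.

A \emph{filling} of a system $S$ is a finite complex $W$ with a cubical map to the subdivision
of $X$, such that $W$ contains $S\times[0,1)$ as an open subset on which the map is the given
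one, and such that the map is a local homeomorphism on $W-S$. If a filling exists, we say that
$S$ \emph{bounds}. The map $W\to X$ is a local isometry. So the universal cover of a component
of $W$ is a convex subcomplex of $\tilde X$ bounded by disjoint hyperplanes. We call $W$
\emph{$R$-fat} if any two of these hyperplanes are at distance at least $R$.

\begin{lemma}\label{basic}
Let $S,S'$ be systems and $R>0$.
\begin{itemize}
\item[(i)] $S\sqcup\bar S$ has an $R$-fat filling.
\item[(ii)] If $S\sqcup S'\sqcup\bar S'$ bounds, then $S$ bounds.
\item[(iii)] If $S$ bounds, then $S$ and $\bar S$ have $R$-fat fillings.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we may take $S$ connected. By (B), the $R$-neighborhood of $S$ in
$\pi_1S\back\tilde X$ embeds in a finite cover of $X$. Cut this cover along $S$. For (ii), glue
$S'$ to $\bar S'$. For (iii), embed a filling of $S$ in a possibly disconnected finite cover of
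$X$, again by (B). The closure of its complement is a filling of $\bar S$. Any filling becomes
$R$-fat when we attach to its boundary the filling from (i).
\end{proof}

Let $\Omega(X)$ be the $\Q$-vector space generated by the isomorphism classes of walls, modulo
the systems which bound. By Lemma~\ref{basic} we have $[\bar S]=-[S]$, and
\begin{equation}\label{zero}
[S]=0\quad\Longleftrightarrow\quad\text{some positive multiple of $S$ bounds.}
\end{equation}
Indeed, if $[S]=0$, then $qS\sqcup S_1\simeq S_2$ for some $q>0$ and bounding systems
$S_1,S_2$. So $qS\sqcup S_1\sqcup\bar S_1$ bounds, and hence so does $qS$.

\begin{lemma}\label{deep}
For each wall $S$ there is a subgroup $\dot H$ of finite index in $\pi_1S$ such that
$[S']/\deg(S'/S)$ has the same value for all connected finite regular covers $S'\to S$ with
$\pi_1S'\subset\dot H$.
\end{lemma}

\begin{proof}
Let $W$ be an $R$-fat filling of $S\sqcup\bar S$. Two hyperplanes of $\tilde X$ preserved by the
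same nontrivial element contain geodesics with the same endpoints. Their distance is therefore
bounded in terms of $X$. So for large $R$ the boundary subgroups form a malnormal family in each
component of $W$.

By (C), there is $\dot H$ such that, for any two covers $S',S''$ as in the statement, $W$ has a
finite cover whose boundary consists of copies of $S'$ over $S$ and copies of $\bar S''$ over
$\bar S$. We may take its degree $q$ to be the same over all components. Then
\[
\frac{q}{\deg(S'/S)}\,[S']-\frac{q}{\deg(S''/S)}\,[S'']=0. \qedhere
\]
\end{proof}

We call such covers \emph{deep}, write $\cl S\in\Omega(X)$ for the common value, and extend
$\cl{\;\cdot\;}$ additively to systems. It has the following properties.
\begin{itemize}
\item[(a)] If $S'\to S$ is any cover of degree $q$, then $\cl{S'}=q\cl S$. Indeed, a wall and a
connected finite cover of it have a common deep cover.
\item[(b)] For all sufficiently large finite regular covers of $X$, the pullback $S'$ of a given
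system $S$ consists of deep covers, by (B). Then $[S']=q\cl S$, where $q$ is the degree.
\item[(c)] If $S$ bounds, then $\cl S=0$, since all pullbacks of $S$ bound.
\end{itemize}

\begin{theorem}\label{cubical}
If $S$ is null-homologous, then $\cl S=0$.
\end{theorem}

\begin{proof}
A filling over a finite cover of $X$ is also a filling over $X$. By (a)--(c), \eqref{zero} and
(B), we may therefore assume that the hyperplanes of $X$ are embedded and two-sided. For such $X$
we use induction on the number of edges, and we may take $X$ connected. If there are no edges,
there are no walls. Otherwise choose a cooriented hyperplane $E$ and put
\[
X_E=X-E\times(-1,1).
\]
This is a locally convex subcomplex, to which the inductive hypothesis applies. Fix $R$ larger
than the constant $R_0$ given by (D) for $\tilde X$ and $\lambda_0=1$.

By (a), and after reversing $E$ if necessary, we may assume $S=S_0\sqcup wE$, where $w\ge0$ and no
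component of $S_0$ covers $E$. Let $f$ be an integer function on the vertices of $X$ whose
coboundary is the cocycle of $S$. The part $S_0|X_E$ of $S_0$ lying over $X_E$ is a
null-homologous system in $X_E$. By (B), a large finite regular cover of $X$ induces deep covers
of its components. Replace $S_0$ by a multiple of its pullback to such a cover, and multiply $w$
and $f$ by the total degree. By induction, \eqref{zero} and Lemma~\ref{basic}, we may then assume
that $S_0|X_E$ has an $R$-fat filling $W\to X_E$.

The number of sheets of $W$ over the vertices of $X$ differs from $f$ by a function which is
locally constant on $X_E$. Adding copies of components of $X_E$ to $W$, we make this difference
constant. Put
\[
J=S_0\times_XE.
\]
This is a system in $E$, cooriented by $S_0$. It is also a system in $S_0$, cooriented by $E$. Let
$P_\pm$ be the pullback of $W$ under $E\times\{\pm1\}\to X_E$. Both $P_+$ and $P_-$ are $R$-fat
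fillings of $J$ in $E$, and $P_+$ has $w$ more sheets than $P_-$ over each vertex of $E$. They
need not be related in any other way, so we cannot simply close up $W$ across $E$. We construct a
piece to insert between them.

By Lemma~\ref{basic}(iii), $\bar J$ has an $R$-fat filling $P'$ in $E$. Then
\[
E_\pm=P_\pm\cup_JP'
\]
are finite covers of $E$, and $\deg E_+-\deg E_-=w$. By Lemma~\ref{basic}(i), applied to the
complex $S_0$, the system $J\sqcup\bar J$ has an $R$-fat filling $D\to S_0$. Form
\begin{equation}
T=E_-\cup_JD\cup_{\bar J}E_+ .
\end{equation}
This complex maps to $X$, with $E_\pm$ going to $E\times\{0\}$. The piece $D$ leaves $E_-$ on its
positive side and arrives at $E_+$ from its negative side.

\emph{We claim that $T$ embeds in a finite cover of $X$.} The universal cover $\tilde T$ of a
component of $T$ is a tree of spaces. Its vertex spaces are the universal covers of components of
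$E_\pm$ and $D$, and they map isomorphically onto convex subcomplexes of $\tilde X$. The images of
two adjacent vertex spaces meet exactly in the lift of $J$ along which they are glued, because
their intersection is connected and agrees locally with that lift. Distinct lifts of $J$ in one
vertex space are at distance at least $R$.

Let $x,x'$ be vertices of $\tilde T$, and let $T_0,\dots,T_s$ be the vertex spaces met along a
shortest path in the tree from $x\in T_0$ to $x'\in T_s$. Put $x_0=x$ and $x_{s+1}=x'$. For
$1\le i\le s$ let $x_i$ be the vertex of $T_i$ nearest to $x_{i-1}$ in $\tilde X$. By the standard
properties of projection to a convex subcomplex, $x_i\in T_{i-1}\cap T_i$, and $x_i$ lies on a
geodesic from $x_{i-1}$ to any vertex of $T_i$, in particular to $x_{i+1}$. Moreover
$d(x_i,x_{i+1})\ge R$ for $1\le i<s$.

So the broken geodesic through the $x_i$ is a path in $\tilde T$ all of whose subpaths of length
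$R$ map to geodesics of $\tilde X$. By (D), $\tilde T\to\tilde X$ is injective and bi-Lipschitz. Thus
each component of $T$ embeds in the cover of $X$ belonging to a quasiconvex subgroup. The claim
follows from (B).

Cut the (possibly disconnected) finite cover first along $E_+\sqcup E_-$ and then along $D$. Call the
result $Q$. The positive side of $E_-$ has been divided into two faces $P_-$ and $P'$. The negative
side of $E_+$ has been divided into two faces $P_+$ and $P'$. Glue the two faces $P'$ to each other.
Glue the faces $P_\pm$ of $Q$ to the faces $P_\pm\times\{0\}$ of
\[
W\cup(P_-\times[-1,0])\cup(P_+\times[0,1]).
\]
The result is a filling over $X$, and its boundary has four parts:
\begin{itemize}
\item[--] $E_+$, from the positive side of $E_+$;
\item[--] $\bar E_-$, from the negative side of $E_-$;
\item[--] the reverse of $\hat D$, from the negative side of $D$, where $\hat D$ is the cover of $S_0$
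obtained by gluing the two ends of $D$ together;
\item[--] a cover $S_1$ of $S_0$, obtained by cutting $S_0$ along $J$ and inserting the positive side
of $D$.
\end{itemize}
Over each component of $S_0$ the degree of $S_1$ exceeds that of $\hat D$ by one. By (a) and (c),
\[
0=\cl{S_1}-\cl{\hat D}+\cl{E_+}-\cl{E_-}=\cl{S_0}+w\cl E=\cl S. \qedhere
\]
\end{proof}

\section{Hypersurfaces which Bound}

Let $N=G\back\h^d$ be as in Theorem~\ref{THB}. A \emph{quasiconvex hypersurface} is a closed
$(d-1)$-manifold $S$ with a cooriented piecewise smooth immersion in $N$, subject to the following
conditions. The universal cover $\tilde S_\alpha$ of each component $S_\alpha$ maps to $\h^d$ by an
injective quasi-isometric embedding, and each of the two components of $\h^d-\tilde S_\alpha$ contains
a half-space. Then $H_\alpha=\pi_1S_\alpha$ is a quasiconvex subgroup of $G$.

A \emph{filling} of $S$ is now a compact hyperbolic manifold $W$ with $\partial W=S$ and a local
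isometry $W\to N$, extending the given map, such that $W$ lies on the positive side of $S$. It is
\emph{$R$-fat} if distinct boundary components of the universal cover of any component are at distance
at least $R$. A hypersurface with a filling is null-homologous. The other half of Theorem~\ref{THB} is
contained in

\begin{theorem}\label{fill}
Suppose $[S]=0$ in $H_{d-1}(N,\Q)$. There is a subgroup $G_0\subset G$ of finite index with the following
property. Let $G'\subset G_0$ be normal and of finite index in $G$, let $S'$ be the pullback of $S$ to
$G'\back\h^d$, and let $R>0$. Then a positive multiple of $S'\to N$ has an $R$-fat filling.
\end{theorem}

\begin{proof}
Choose $o\in\h^d$ lying on no lift of $S$, and identify $G$ with $Go$. Each lift of a component of $S$
partitions $G$ into two sets. Add to these the partitions given by the hyperplanes of a proper cocompact
cubulation of $G$, and let $\tilde X$ be the dual cube complex. By (E), $G$ acts cocompactly on
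$\tilde X$. The number of partitions separating $1$ from $g$ tends to infinity with $g$, so the action is
proper. It is free since $G$ is torsion-free. Put $X=G\back\tilde X$.

The group $H_\alpha$ has finite index in the stabilizer of the corresponding hyperplane, and so it
defines a wall in $X$. The cocycle of the resulting system represents the homomorphism $G\to\Z$ given by
intersection with $S$, which is zero. By Theorem~\ref{cubical}, (b) and \eqref{zero}, there is $G_0$ such
that a multiple of the system corresponding to $S'$ bounds. By Lemma~\ref{basic} it has an $R'$-fat
filling for every $R'$.

Take a component of this filling with nonempty boundary, and let $\Lambda\subset G$ be its fundamental
group. Its universal cover is the complement in $\tilde X$ of a $\Lambda$-invariant family of
half-spaces, any two at distance at least $R'$. Each of these corresponds to the negative side
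$O\subset\h^d$ of a lift of a component of $S'$, and it contains the same points of $G$ as $O$ does. So
the quasi-isometry between $\tilde X$ and $\h^d$ matches the half-spaces with the regions $O$ up to a
bounded distance, independent of $R'$. For large $R'$ the regions $O$ are therefore at distance at least
$R$ from one another. Put
\[
W=\Lambda\back\Bigl(\h^d-\bigcup O\Bigr).
\]
Every point of $\h^d-\bigcup O$ is at bounded distance from some $\partial O$ or from a point of $Go$
outside all the $O$. Hence $W$ is compact. The stabilizer of $O$ in $\Lambda$ is that of the corresponding
half-space of $\tilde X$, so $\partial W$ consists of the prescribed components of $S'$. The union of these
manifolds $W$ is the required filling.
\end{proof}

The following lemma will be used to make fillings connected.

\begin{lemma}\label{connect}
Let $S$ be a nonempty quasiconvex hypersurface and $R>0$. Then $S\sqcup\bar S$ has a connected $R$-fat
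filling $Q$, obtained by cutting a finite cover of $N$, with a surjection $\pi_1Q\to\Z$ which is trivial
on every boundary component.
\end{lemma}

\begin{proof}
Add to $S$ an extra copy $S_*$ of one of its components. For each component $S_\alpha$, choose on each
side of $\tilde S_\alpha$ a small half-space $A$, at distance more than $R$ from $\tilde S_\alpha$, whose
$H_\alpha$-translates have disjoint closures in the closed ball. This is possible because $H_\alpha$ acts
properly discontinuously off its limit set.

In one further copy of $\h^d$ choose half-spaces $A'$ with disjoint closures, one for each $A$. The pairs
of fixed points of elements of $G$ are dense, so there is $\gamma\in G$ with $\gamma(\h^d-A)\subset A'$.
Remove $A$ from $H_\alpha\back\h^d$, remove $\gamma(\h^d-A)$ from the extra copy of $\h^d$, and glue by
$\gamma$.

Doing this for all $A$ gives a connected covering space of $N$. Its group is quasiconvex, by the Klein
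combination theorem. It contains $S\sqcup S_*$ with an embedded $R$-neighborhood, and all sides of all
components are joined by arcs in the complement. By (B), the neighborhood and the arcs embed in a
connected finite cover of $N$. Let $Q$ be this cover cut along $S$. Intersection with $S_*$ gives the
surjection.
\end{proof}

\section{Bent Special Cycles with Large Faces}

We fix $\T$ and $Y^0$ as in Proposition~\ref{start}. Let $Y$ be a $d$-complex, and let $\tilde Y$ be the
universal cover of one of its components. It has a path metric and a developing map to $B$. The
\emph{cells} of $\tilde Y$ are the components of the preimages of the $C_\tau$. The \emph{star} of a cell
$e$ is the union of the cells whose closure contains $e$.

\begin{definition}
$Y$ is \emph{$R$-fat} if, for each such $\tilde Y$,
\begin{itemize}
\item[(F1)] the closure of every cell maps homeomorphically onto a convex subset of $B$;
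\item[(F2)] every closed ball of radius $R$ lies in the star of a cell.
\end{itemize}
\end{definition}

Assume (F1), and let $e$ have label $\sigma$. By convexity, each cell in the star of $e$ maps into the cell
of $K_\sigma$ with the same germ along $e$, and distinct cells have distinct germs. So the star maps
homeomorphically, with its labels, onto an open subset of the $d$-skeleton of $K_\sigma$. This subset is
star-shaped about any point of $e$.

Now let $Y$ be a $(d-1)$-complex and $\dim\tau=d$. We define $S_\tau(Y)$ to be the space of pairs consisting
of a point of $Y$ and a germ, at that point, of a $d$-dimensional cell of the local model whose label lies
in $\G\tau$. Over a part of $Y$ modelled on $K_\sigma$, it is modelled on the disjoint union of the
boundaries $\partial P$ of such cells $P$ of $K_\sigma$. Thus $S_\tau(Y)$ is a closed $(d-1)$-manifold. It maps
to $Y$, and it is immersed in $C_\tau$ as a locally convex hypersurface, cooriented towards the cells $P$.

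Suppose we are given a filling $W_\tau$ of $S_\tau(Y)$ for each $\tau\in\G\back\T$ of dimension $d$. Attaching
these to $Y$ supplies each missing germ of a cell exactly once. Hence
\begin{equation}\label{attach}
Y'=Y\cup\coprod_\tau W_\tau
\end{equation}
is a $d$-complex. Conversely, every $d$-complex arises in this way from its $(d-1)$-skeleton. If we regard
$\mu_\tau(Y')$ as a $d$-chain in $C_\tau$, its boundary is the cycle $S_\tau(Y)$.

\begin{lemma}\label{global}
There are $R_0$ and $\lambda$, depending only on $\T$, such that the following holds for every $R$-fat complex
$Y$ with $R\ge R_0$.
\begin{itemize}
\item[(i)] $\tilde Y\to B$ is a $\lambda$-bi-Lipschitz embedding. In the ball of radius $R/\lambda$ in $B$ about
any of its points, $\tilde Y$ coincides with a skeleton of some $K_\sigma$, together with the labels.
\item[(ii)] If $Y$ is a $(d-1)$-complex and $\dim\tau=d\ge2$, then $S_\tau(Y)$ is a quasiconvex hypersurface in
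$C_\tau$. The universal covers of its components are $\lambda$-bi-Lipschitz embedded.
\end{itemize}
\end{lemma}

\begin{proof}
For polyhedral cones $Q,Q'$ there is $c\ge1$ with $\dist(u,Q\cap Q')\le c\dist(u,Q')$ for all $u\in Q$. Let
$P,P'$ be closed cells of $K_\sigma$, and let $Z\in P$, $Z'\in P'$. Lemma~\ref{cone} then gives
$d(Z,P\cap P')\le c\,d(Z,Z')$. So on any union of closed cells of $K_\sigma$, the path metric is at most
$\lambda_0=2c+1$ times the metric of $B$. Since $\G\back\T$ is finite, one $\lambda_0$ serves for all $\sigma$.

A geodesic of length at most $R$ in $\tilde Y$ lies in a star containing the $R$-ball about its initial point.
It maps to a shortest path in the skeleton of $K_\sigma$, because a shorter path would lift to this star with
the same endpoints. So it is $\lambda_0$-bi-Lipschitz embedded in $B$, and (D) gives the first assertion of (i)
with some $\lambda\ge\lambda_0$. It follows that the points of $\tilde Y$ in a ball of radius $R/\lambda$ about a
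point of $\tilde Y$ belong to one star. Conversely, the points of the skeleton of $K_\sigma$ in that ball are
reached by paths of length at most $R$, and these paths lift. This proves (i).

Let $\tilde S$ be the universal cover of a component of $S_\tau(Y)$. The intersection of a star with a boundary
$\partial P$ is star-shaped, hence simply connected. So each component of the part of $\tilde S$ lying over a
star maps homeomorphically onto such an intersection. The argument for (i) therefore applies to $\tilde S$, with
the models $\partial P$.

It remains to find half-spaces on both sides of $\tilde S$. The closed positive side is connected and locally
convex, hence convex. So the negative side contains a half-space. Next take a point $Z$ in a cell of least
dimension of $\tilde S$. In the ball of radius $R/\lambda$ about $Z$, the positive side agrees with a cell $P$ of a
model $K_\sigma$ with $Z\in B_\sigma$. This $P$ contains a round cone with vertex $Z$ whose angle is bounded below
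in terms of $\T$. Hence the positive side contains points whose distance from $\tilde S$ tends to infinity with
$R$. On the other hand, the convex hull of $\tilde S$ lies within a distance of $\tilde S$ bounded in terms of
$\lambda$. For large $R_0$ the positive side thus contains a point outside this convex hull, and with it a
half-space.
\end{proof}

\begin{proposition}\label{inflate}
For each $0\le d\le k$ and each $R>0$ there are an $R$-fat $d$-complex $Y$ and positive integers $a,b$ such that,
almost everywhere,
\begin{equation}\label{mult}
\mu_\tau(Y)=a\,\mu_\tau(Y^0)+b\qquad\text{for all $\tau\in\T$ of dimension $d$.}
\end{equation}
For $d=k$ we can take $Y$ connected.
\end{proposition}

\begin{proof}
A $0$-complex is a finite set, with arbitrary multiplicities. So let $d\ge1$. By induction there is an $R'$-fat
$(d-1)$-complex $Y$ satisfying \eqref{mult} in dimension $d-1$, where $R'=\max(R_0,2\lambda R)$.

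Let $\dim\tau=d$. As a cycle in $C_\tau$, the hypersurface $S_\tau(Y)$ is the sum of the chains
$\mu_\sigma(Y)\,C_\sigma$, cooriented towards $P$. The sum is over the pairs $(\sigma,P)$ modulo $\G_\tau$, where
$\dim\sigma=d-1$ and $P$ is a cell of $K_\sigma$ with label $\tau$. By Lemma~\ref{balance} the contributions of the
constant $b$ cancel in pairs. Therefore
\begin{equation}\label{null}
S_\tau(Y)=a\,\partial\mu_\tau(Y^0)
\end{equation}
as cycles, and $S_\tau(Y)$ is null-homologous in $C_\tau$.

If $d=1$, then $S_\tau(Y)$ is a signed finite set of total weight zero on a circle, and we fill it by arcs of length
more than $2R$. If $d\ge2$, then Theorem~\ref{fill} applies, by (A) and Lemma~\ref{global}. It gives a subgroup of
finite index in each $\G_\tau$. By (A), some normal subgroup $\G'$ of finite index in $\G$ meets each $\G_\tau$ inside
this subgroup. Replace $Y$ by a suitable number of copies of its pullback to $\G'\back B$. This preserves fatness and
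multiplies $a$ and $b$ by the same integer. Now every $S_\tau(Y)$ has a $(2R+1)$-fat filling $W_\tau$.

Define $Y'$ by \eqref{attach}. By \eqref{null}, the chain $\mu_\tau(Y')-a\mu_\tau(Y^0)$ is a cycle of top dimension in
the connected manifold $C_\tau$. So it is a constant $b_\tau\in\Z$. Adding closed copies of $C_\tau$ to $W_\tau$, we make
all $b_\tau$ equal and positive. This gives \eqref{mult}.

We check that $Y'$ is $R$-fat. The fundamental groups of the components of $S_\tau(Y)$ inject into $\G$. So $\tilde Y'$
is a tree of copies of spaces $\tilde Y$ and $\tilde W_\tau$, glued along copies of spaces $\tilde S$. Each $W_\tau$ has
locally convex boundary, so $\tilde W_\tau$ develops onto a convex set. This gives (F1).

For (F2), a ball of radius $R$ which meets no copy of $\tilde Y$ lies in a single cell. Otherwise it lies in the ball of
radius $2R$ about a point $y$ of some $\tilde Y$. Let $e$ be a cell of $\tilde Y$ whose star contains the ball of radius
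$2\lambda R$ about $y$ in $\tilde Y$. A path of length at most $2R$ from $y$ which enters some $\tilde W_\tau$ can leave it
only through the same boundary component $\tilde S$. By Lemma~\ref{global}(ii), such an excursion can be replaced by a
path in $\tilde S$ at most $\lambda$ times as long. (For $d=1$, $\tilde S$ is a point.) So every point of $\tilde Y$ on the
path lies in the star of $e$. If the path ends inside some $\tilde W_\tau$, then $\partial\tilde W_\tau$ contains such a point,
and hence contains $e$. Thus the whole ball lies in the star of $e$ in $\tilde Y'$.

Finally let $d=k\ge2$. We equalize the $b_\tau$ in another way. Each $S_\tau(Y)$ is nonempty, by Proposition~\ref{start} and
because $\mu_\sigma(Y)>0$ for $\dim\sigma=k-1$. Discard the closed components of $W_\tau$, and attach a $(2R+1)$-fat manifold
$Q_\tau$ given by Lemma~\ref{connect}. Then $W_\tau$ is connected, and it has connected cyclic covers of all degrees which are
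trivial over its boundary. Let $q_\tau$ be the degree of $Q_\tau$ over $C_\tau$, and let $s=\prod_\tau q_\tau$. Replace $Y$ by $s$
copies of itself and each $W_\tau$ by its $s$-fold cyclic cover. Now all $b_\tau$ are divisible by $s$.

Attaching a further copy of $Q_\tau$ to $W_\tau$ raises $b_\tau$ by $q_\tau$. It keeps $W_\tau$ connected and fat, with the same
boundary. So we can again make all $b_\tau$ equal and positive. The manifolds $W_\tau$ cover $Y'$, and those belonging to adjacent
data meet, since $\mu_\sigma(Y)>0$. By Proposition~\ref{start}(iii), $Y'$ is connected.
\end{proof}

\begin{theorem}\label{bent}
For every $R>0$, a positive multiple of $z$ is represented by a connected $R$-fat bent special cycle.
\end{theorem}

\begin{proof}
Take $d=k$ in Proposition~\ref{inflate}. By \eqref{chain} and \eqref{mult}, the class of $Y$ is
$a[Y^0]+b\sum_\tau[C_\tau]$. The sum vanishes because $\T$ is closed under reversal.
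\end{proof}

\section{The Passage to Minimal Submanifolds}

We now prove Theorem~\ref{THA}. We first choose $\eta$ small in terms of $p$ and $\varepsilon$. We then choose $\T$, and finally we
take $Y$ from Theorem~\ref{bent} with $R\ge\max(R_0,10\lambda)$.

By Lemma~\ref{global}, $\Lambda=\pi_1Y$ is a convex cocompact subgroup of $\G$, and $\tilde Y$ is a closed subset of $B$. In the ball
of radius $10$ about any of its points it agrees with some $K_\sigma$. So Lemma~\ref{flat} applies to $\tilde Y$. Note that its
constants do not depend on $\T$.

For $Z$ in a top dimensional cell of $\tilde Y$, the linear map $\ell_Z$ is determined by the label. Fix a smooth function
$\chi\ge0$ which equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. On the $1$-neighborhood of $\tilde Y$ define
\begin{equation}
\Phi(Z')=\frac{\int_{\tilde Y}\chi(d(Z,Z'))\,\ell_Z(Z')\,dZ}{\int_{\tilde Y}\chi(d(Z,Z'))\,dZ}\in\R^n.
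\end{equation}
This is a smooth $\Lambda$-invariant map. Since $\tilde Y$ is locally an $O(\eta)$-Lipschitz graph, the denominator is bounded below
and the domains of integration have bounded volume. So Lemma~\ref{flat} gives $\Phi-\ell_Z=O(\eta)$ in $C^4$ on the unit ball about
any $Z\in\tilde Y$.

It follows that $\tilde\Sigma=\Phi^{-1}(0)$ is a properly embedded smooth submanifold, framed by $d\Phi$, which is locally
$O(\eta)$-close in $C^4$ to the planes $\ell_Z=0$. Near each $Z$, both $\tilde Y$ and $\tilde\Sigma$ are $O(\eta)$-Lipschitz graphs over
the same plane. Hence the nearest point projection $\tilde Y\to\tilde\Sigma$ is an equivariant orientation preserving homeomorphism,
which moves points by $O(\eta)$. Therefore $\Sigma=\Lambda\back\tilde\Sigma$ is a closed connected $O(\eta)$-geodesic manifold immersed
in $M$. It has trivial normal bundle, and the immersion is homotopic to $Y\to M$.

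It remains to make $\Sigma$ minimal. The mean curvature of the graph of a small normal field $u$ has the form
\[
H_0+\mathcal Ju+\mathcal Q(u),\qquad \mathcal J=-\nabla^*\nabla-k+O(\eta).
\]
Here $H_0=O(\eta)$ in $C^{0,1/2}$, the error in $\mathcal J$ is measured as an operator from $C^{2,1/2}$ to $C^{0,1/2}$, and
$\mathcal Q$ is a smooth map between these spaces vanishing to second order at $0$.

The operator $\nabla^*\nabla+k$ is invertible on $\Sigma$. The maximum principle applied to $|u|^2$ gives
$k\|u\|_\infty\le\|(\nabla^*\nabla+k)u\|_\infty$. By the Schauder estimates on unit balls of $\tilde\Sigma$, the inverse of $\mathcal J$ is
then bounded from $C^{0,1/2}$ to $C^{2,1/2}$. This bound and the bounds on $\mathcal Q$ depend only on $p$. The contraction principle
now gives a solution $u=O(\eta)$ in $C^{2,1/2}$ of the minimal submanifold equation, and $u$ is smooth by elliptic regularity. Its
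graph is a minimal $O(\eta)$-geodesic immersion, regularly homotopic to $\Sigma\to M$. This completes the proof of
Theorem~\ref{THA}. \qed

\end{document}
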